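\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ee}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\title{Uniqueness of weak solutions for the half-wave maps equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

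\begin{document}

\begin{abstract}
We study the half-wave maps equation, an undamped and energy-critical nonlocal
Landau--Lifshitz equation, on the line and on the circle. We prove that weak
solutions of finite energy are determined by their initial data. No smallness,
strong continuity in time or energy inequality is assumed.

Uniqueness holds in fact in a larger class of Onsager type, with one third of a
derivative in $L^3$. It follows that every weak solution of finite energy conserves
the energy, and that the equation is globally and unconditionally well posed in
$W^{1/p,p}$ for $2\le p\le3$. For $p>2$ this includes data of infinite energy.

The proof compares two solutions in a norm far below the energy level. It combines
a commutator estimate for the precession term with a Wiener--Hopf factorization.
\end{abstract}

\maketitle

\section{Introduction}

\noindent The subject of this paper is the Cauchy problem for the half-wave maps
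equation
\begin{equation}\label{hwm}
\begin{cases}
\,\partial_tM=M\wedge|D|M\qquad & I\times X,\\
\,|M|=1 & I\times X,\\
\,M_{|t=0}=M_0 & X,
\end{cases}
\end{equation}
where $I$ is a time interval containing $0$ and $X$ is either $\RR$ or
$\TT=\RR/2\pi\mathbb Z$. The unknown $M=M(t,x)\in\Sp\subset\RR^3$ is the
magnetization, $\wedge$ is the vector product, and
\[
|D|f(x)=\frac1\pi\,\mathrm{p.v.}\!\int_\RR\frac{f(x)-f(x')}{(x-x')^2}\,dx'
\]
is the square root of $-\partial_x^2$. Functions on $\TT$ are always regarded as
periodic functions on $\RR$. Smooth solutions conserve the energy
$E(M)=\frac12\int_XM\cdot|D|M$. On the line, $E$ is invariant under the scaling
$M(\lambda t,\lambda x)$ of the equation, so the problem is energy-critical.

\noindent Our main results are the uniqueness of weak solutions
(Theorem~\ref{thm:uniq}) and global well-posedness in critical spaces which
contain the energy space (Theorem~\ref{thm:gwp}).

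\subsection{Origin of the model and related works}$\,$

\noindent Equation \eqref{hwm} describes the undamped precession of a chain of spins
with inverse-square interaction. It was introduced as a continuum limit of the
classical Haldane--Shastry chain by Zhou and Stone \cite{ZS} and by Lenzmann and
Schikorra \cite{LS}; see \cite{Le} for a survey. The equation has neither parabolic
smoothing nor dispersive decay. Global weak solutions have been obtained by
approximation and compactness \cite{PG,Liu}, a method which does not yield
uniqueness. A uniqueness theorem in dimension $d\ge3$, for more regular solutions,
is proved in \cite{ERS}.

\smallskip\noindent G\'erard and Lenzmann found a Lax pair for \eqref{hwm} in
\cite{GL18}, and proved in \cite{GL24} that rational data on the line generate
global solutions. In \cite{GL26} they showed, by means of an explicit formula, that
the flow of rational data on $\TT$ has a unique continuous extension to
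$H^{1/2}(\TT;\Sp)$, and they announced the corresponding result on $\RR$. Tang and
Tian \cite{TT} have since proved global well-posedness at the same regularity on the
line, together with ill-posedness in $H^s$ for $s<1/2$.

\smallskip\noindent These results single out one distinguished solution for each
datum of finite energy. As far as we know, it has remained open whether other weak
solutions of finite energy can start from the same datum, and whether a weak solution
can gain or lose energy. We answer both questions in the negative.

\subsection{Main results}$\,$

\noindent By the skew-symmetry of the vector product, the precession term is a
commutator. For a bounded map $M$ and a scalar function $\varphi\in C_c^\infty(\RR)$
we set
\begin{equation}\label{defN}
\NN(M,\varphi):=-\frac1{2\pi}\lim_{\epsilon\to0}\iint_{|x-x'|>\epsilon}
\frac{\varphi(x)-\varphi(x')}{(x-x')^2}\,M(x)\wedge M(x')\,dx\,dx'.
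\end{equation}
The limit always exists (cf.\ Lemma~\ref{lem:N}). Symmetrization in $(x,x')$ shows
that it equals $\int\varphi\,M\wedge|D|M$, in the usual sense, when $M$ is smooth
with bounded derivatives or has finite energy.

\begin{definition}[Weak solutions]\label{def:weak}
Let $I$ be a compact interval. A measurable map $M:I\times\RR\to\RR^3$ with $|M|=1$
almost everywhere is a weak solution if $t\mapsto M(t)$ is weakly-$*$ continuous in
$L^\infty(\RR)$ and
\begin{equation}\label{weak}
\int_\RR\varphi\,\big(M(t)-M(s)\big)\,dx=\int_s^t\NN(M(\tau),\varphi)\,d\tau
\qquad\text{for all } s,t\in I,\ \varphi\in C_c^\infty(\RR).
\end{equation}
It is an \emph{Onsager solution} if in addition
\begin{equation}\label{O}
\lim_{h\to0}\ \frac1{|h|}\int_I\int_\RR
\frac{|M(t,x+h)-M(t,x)|^3}{1+x^2}\,dx\,dt=0 .
\end{equation}
A solution is global if it is defined on every compact interval.
\end{definition}

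\noindent Weak continuity in time is not a restriction: by Lemma~\ref{lem:N} it holds
for every distributional solution, after a change on a null set of times. Note that
$|M(t)|\le1$ for every $t\in I$.

\begin{theorem}\label{thm:uniq}
Two Onsager solutions of \eqref{hwm} on $I$ which agree at one time agree on $I$.
\end{theorem}

\noindent To state the consequences, let $\Delta_hf:=f(\cdot+h)-f$, and let
$\|\cdot\|_q$ be the norm of $L^q:=L^q(\RR,\nu)$, where
$d\nu=\frac{dx}{\pi(1+x^2)}$. We set
\[
[f]_p^p:=\int_X\int_\RR\frac{|\Delta_hf(x)|^p}{h^2}\,dh\,dx,\qquad
\WW^p(X):=\big\{M:X\to\Sp\ :\ [M]_p<\infty\big\},
\]
and give $\WW^p(X)$ the distance $\|M-\widetilde M\|_2+[M-\widetilde M]_p$. This is
the critical space $\dot W^{1/p,p}(X;\Sp)$, which increases with $p$. Since
$E(M)=[M]_2^2/4\pi$, the energy space is $\WW^2(X)$.

\begin{theorem}\label{thm:gwp}
Let $X\in\{\RR,\TT\}$, $2\le p\le3$ and $M_0\in\WW^p(X)$. Then \eqref{hwm} has a
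global weak solution $M\in C(\RR;\WW^p(X))$, and $\sup_t[M(t)]_p\le C_p[M_0]_p$.
For every $T>0$ the map $M_0\mapsto M$ is continuous from $\WW^p(X)$ to
$C([-T,T];\WW^p(X))$. Any weak solution on $I\times X$ with datum $M_0$ and
$\int_I[M(t)]_p^p\,dt<\infty$ coincides with this one. If $p=2$, the energy is
conserved.
\end{theorem}

\begin{cor}\label{cor:energy}
Every weak solution on $I\times X$ with $\int_IE(M(t))\,dt<\infty$ belongs to
$C(I;\WW^2(X))$, has constant energy, and is a limit of rational solutions in this
space. Moreover, let $M_1,M_2$ be two such solutions on $[-T,T]\times\TT$ with
energies at most $E_0$, and let $\ee:=\|M_1(0)-M_2(0)\|_2\in(0,\frac12]$. Then
\begin{equation}\label{logstab}
\sup_{|t|\le T}\|M_1(t)-M_2(t)\|_{L^2(\TT)}
\le C_T\big(1+\sqrt{E_0}\big)\Big(\ln\frac1\ee\Big)^{-1/4}.
\end{equation}
\end{cor}

\begin{remark}
For $p=2$, the existence of a continuous flow is the result of \cite{GL26,TT}; the
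new assertion is that there are no other weak solutions. For $p>2$ the space
$\WW^p(X)$ contains maps of infinite energy. For instance, $\WW^3(\TT)$ contains all
H\"older continuous maps of exponent larger than $1/3$. There is no conflict with the
ill-posedness result of \cite{TT}, which rests on data with a jump.
\end{remark}

\begin{remark}
Theorem~\ref{thm:uniq} requires neither periodicity nor decay. For a moving jump the
quotient in \eqref{O} is bounded but does not tend to zero. We do not know whether
uniqueness can fail at that borderline.
\end{remark}

\noindent Our estimates have features in common with the uniqueness argument of De Anna, Kortum and
Schl\"omerkemper \cite{DKS} for magnetoviscoelastic fluids. They measure the
difference of two solutions in a norm weaker than the energy norm, where the
precession term reduces to a commutator, and they close their estimate with a
frequency cut-off depending logarithmically on that difference. Two
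obstacles are specific to \eqref{hwm}:
\begin{itemize}
\item there is no dissipation to absorb the commutator;
\item the regularity of the solutions is critical, so that no gain of derivatives is
available for a Gronwall estimate of $M_1-M_2$ in a Sobolev norm.
\end{itemize}

\noindent For the first, we use the commutator estimate of Constantin, E and Titi
\cite{CET}. The error is then cubic in the increments of $M$, and vanishes in the
limit under \eqref{O}. This condition is modelled on the one of \cite{CCFS} for the
Euler equations.

\noindent For the second, we weaken the norm much further and measure the harmonic
extension of $M_1-M_2$ at a positive height (cf.\ Proposition~\ref{prop:diff}). Let
$\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices and $U=M\cdot\sigma$, so
that $U=U^*$ and $U^2=\Id$. Write $\partial_xU=A+A^*$, with $A$ holomorphic in the
upper half-plane. For smooth solutions, \eqref{hwm} reads
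\begin{equation}\label{matrixform}
\partial_tU=-UA-A^*U
\end{equation}
(cf.\ \eqref{alg}). We show that, for every Onsager solution, the Wiener--Hopf factor
of $\Id-U/\mu$ is transported with speed $\mu$ inside the half-plane. There the
coefficient $A$ is smooth and Gronwall's lemma applies. The commutator estimate gives
this transport law for real $\mu\ge2$, where the factor is bounded, and analytic
continuation extends it to all $\mu\notin[-1,1]$.

\noindent The transport law is a form of the Lax pair of \cite{GL18}. Lax pairs
written through functions analytic on the two sides of the axis go back to the
Benjamin--Ono equation \cite{FA}; see \cite{BKL} for a relative of \eqref{hwm}.
Comparing two factorizations by Cauchy's theorem is a classical device for
Riemann--Hilbert problems. Spectral objects were used to prove unconditional
uniqueness for KdV in \cite{CKV}; see also \cite{Ou}.

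\smallskip\noindent The paper is arranged as follows. Section~\ref{sec:ex} derives
Theorem~\ref{thm:gwp} from Theorem~\ref{thm:uniq}. Section~\ref{sec:tool} collects
the tools from Hardy spaces. Section~\ref{sec:uniq} proves Theorem~\ref{thm:uniq} and
Corollary~\ref{cor:energy}, up to two estimates which are postponed to
Section~\ref{sec:tech}.

\section{Existence of weak solutions}\label{sec:ex}

\noindent In this section we prove Theorem~\ref{thm:gwp}, taking
Theorem~\ref{thm:uniq} for granted. The proof of the latter uses nothing from this
section except Lemma~\ref{lem:N} and its consequence \eqref{mean}. We proceed in
three steps.
\begin{enumerate}[1.]
\item We construct a solution as a limit of rational ones, with an inequality for a
Schatten norm equivalent to $[M]_p$.
\item We use uniqueness backward in time to turn this inequality into an equality.
\item We deduce strong continuity from uniform convexity.
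\end{enumerate}
Throughout the paper, $C$ and $c$ denote positive constants which may change from
line to line. We begin with the weak formulation. Let
$\|\varphi\|_*:=\sum_{k=0}^2\int_\RR\sup_{|x'-x|\le1}|\varphi^{(k)}(x')|\,dx$.

\begin{lemma}\label{lem:N}
Let $\|M\|_\infty\le1$ and let $\varphi\in C^\infty(\RR)$ satisfy
$\|\varphi\|_*<\infty$. Then the limit \eqref{defN} exists and
$|\NN(M,\varphi)|\le C\|\varphi\|_*$. If $\|M^n\|_\infty\le1$ and $M^n\to M$ in
$L^2_\loc$, then $\NN(M^n,\varphi)\to\NN(M,\varphi)$.
\end{lemma}

\begin{proof}
By Taylor's formula,
\[
\frac{\varphi(x)-\varphi(x')}{(x-x')^2}
=\varphi'(x)\frac{\mathbf 1_{|x-x'|<1}}{x-x'}+k(x,x'),
\qquad\iint|k|\le C\|\varphi\|_*.
\]
The operators with kernels $\mathbf 1_{\epsilon<|x-x'|<1}/(x-x')$ are uniformly
bounded from $L^2(j-1,j+2)$ to $L^2(j,j+1)$, and converge strongly as $\epsilon\to0$.
Since $\sum_{j\in\mathbb Z}\sup_{(j,j+1)}|\varphi'|\le\|\varphi\|_*$, all the claims
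follow by dominated convergence.
\end{proof}

\noindent By truncation, \eqref{weak} holds for every smooth $\varphi$ with
$\|\varphi\|_*<\infty$, in particular for Poisson kernels. Next fix
$\varphi\in C_c^\infty(\RR)$ with $\int\varphi=1$ and set
$\varphi_R=R^{-1}\varphi(\cdot/R)$. Since
$\NN(M,\varphi_R)=R^{-1}\NN(M(R\,\cdot),\varphi)$, every weak solution satisfies
\begin{equation}\label{mean}
\Big|\int_\RR\varphi_R\,\big(M(t)-M(s)\big)\,dx\Big|\le\frac{C|t-s|}R .
\end{equation}
In particular, periodic weak solutions conserve their mean.

\begin{lemma}\label{lem:emb}
Let $2\le p\le3$. A weak solution on $I\times X$ with $\int_I[M(t)]_p^p\,dt<\infty$ is
an Onsager solution.
\end{lemma}

\begin{proof}
Let $h>0$. We average
$\|\Delta_hM\|_{L^p(X)}\le\|\Delta_{h'}M\|_{L^p(X)}+\|\Delta_{h-h'}M\|_{L^p(X)}$ over
$h'\in(0,h)$ and obtain
\begin{equation}\label{incr}
\|\Delta_hM\|_{L^p(X)}^p\le2^ph\int_0^h\|\Delta_{h'}M\|_{L^p(X)}^p\frac{dh'}{h'^2}.
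\end{equation}
The same bound holds for $\Delta_{-h}M$. Since $|M|\le1$, we have
$\|\Delta_{\pm h}M\|_3^3\le C\|\Delta_{\pm h}M\|^p_{L^p(X)}$. Integration in time and
dominated convergence give \eqref{O}.
\end{proof}

\noindent Let $\Pi_X$ be the projection of $L^2(X;\CC^2)$ onto nonnegative
frequencies, and let $\mathsf H_M:=[\Pi_X,M\cdot\sigma]$. Peller's theorem
\cite[Chapter 6]{Pe} states that, for bounded $M$ and $1<p<\infty$, the Schatten norm
satisfies
\begin{equation}\label{peller}
c_p[M]_p\le\|\mathsf H_M\|_{\Sch_p}\le C_p[M]_p .
\end{equation}
For $p=2$, $\|\mathsf H_M\|_{\Sch_2}^2$ is a constant multiple of $E(M)$. A map is
called rational if it is a rational function of $x$ (for $X=\RR$) or of $e^{ix}$ (for
$X=\TT$). We use the following known result.

\begin{theorem}[G\'erard--Lenzmann \cite{GL18,GL24,GL26}]\label{thm:GL}
Rational maps are dense in $\WW^2(X)$. Each of them generates a global smooth
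solution of \eqref{hwm}, which is rational at all times, and along which the singular
values of $\mathsf H_{M(t)}$ are constant.
\end{theorem}

\noindent We recall the reason for the last assertion. For the Toeplitz operator
$\mathsf T=\Pi_XU\Pi_X$, equation \eqref{matrixform} gives
$\partial_t\mathsf T=[A-\partial_x\circ\mathsf T,\mathsf T]$. The operator
$1-\mathsf T^2$ has finite rank and smooth range, so the traces of its powers are
constant. Its nonzero eigenvalues are the squared singular values of $\mathsf H_M$,
up to a doubling of multiplicities.

\noindent Rational maps are also dense in $\WW^p(X)$ for $p\ge2$. Indeed, smooth maps
are dense in $\WW^p(\TT)$ by \cite{BM}, and $[f]_p^p\le(2\|f\|_\infty)^{p-2}[f]_2^2$.
The Cayley transform carries the statement to $\RR$, because it preserves both
$[\cdot]_p$ and rationality.

\begin{proof}[Proof of Theorem~\ref{thm:gwp}]
We first record a compactness property. Let $(M^n)$ be global weak solutions with
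$|M^n(t)|=1$ for all $t$ and $\sup_{n,t}[M^n(t)]_p<\infty$. By \eqref{incr}, the
maps $M^n(t)$ lie in a compact subset of $L^2_\loc$. By Lemma~\ref{lem:N} they are
equicontinuous in time as distributions, hence also in $L^2_\loc$. A subsequence
therefore converges in $C([-T,T];L^2_\loc)$ for every $T$, and the limit $M$ is a weak
solution by Lemma~\ref{lem:N}. If $t_n\to t$, then
$\mathsf H_{M^n(t_n)}\to\mathsf H_{M(t)}$ in the strong operator topology. By
\eqref{peller} this sequence is bounded in $\Sch_p$, so it converges weakly in
$\Sch_p$.

\smallskip\noindent\emph{Step 1.} Apply this to the solutions of
Theorem~\ref{thm:GL} with rational data $M_0^n\to M_0$ in $\WW^p(X)$. We obtain a
global weak solution $M$ with datum $M_0$ and, by lower semicontinuity,
\begin{equation}\label{schatten}
\|\mathsf H_{M(t)}\|_{\Sch_p}\le\|\mathsf H_{M_0}\|_{\Sch_p}\qquad\text{for all }t.
\end{equation}
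Thus $[M(t)]_p\le C_p[M_0]_p$. The uniqueness statement follows from
Lemma~\ref{lem:emb} and Theorem~\ref{thm:uniq}.

\smallskip\noindent\emph{Step 2.} Fix $t_0$ and apply Step 1 to the datum $M(t_0)$.
By uniqueness, the resulting solution is $M(t_0+\cdot)$. Evaluating \eqref{schatten}
for it at time $-t_0$, we see that \eqref{schatten} is an equality. For $p=2$ this is
the conservation of energy.

\smallskip\noindent\emph{Step 3.} Let $M_0^n\to M_0$ in $\WW^p(X)$ be arbitrary, let
$M^n$ be the corresponding solutions, and let $t_n\to t$. By compactness and
uniqueness, $M^n(t_n)\to M(t)$ in $L^2_\loc$, and
$\mathsf H_{M^n(t_n)}\rightharpoonup\mathsf H_{M(t)}$ in $\Sch_p$. By Step 2 the norms
converge. Since $\Sch_p$ is uniformly convex \cite{Mc}, the convergence is strong,
and \eqref{peller} gives $M^n(t_n)\to M(t)$ in $\WW^p(X)$. Hence
$(t,M_0)\mapsto M(t)$ is jointly continuous, which proves the remaining claims.
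\end{proof}

\section{Hardy space toolbox}\label{sec:tool}

\noindent We recall here some facts on Hardy spaces, for which we refer to \cite{Ga}.
Functions take values in the $2\times2$ complex matrices, $|\cdot|$ is the operator
norm, and the scalar product of $L^2$ is $\int\mathrm{tr}(fg^*)\,d\nu$.

\noindent The map $z\mapsto(z-i)/(z+i)$ sends the upper half-plane $\CC_+$ to the unit
disc, and $\nu$ to the normalized arc length. Let $\HH^q\subset L^q$ be the Hardy
space of the disc, transported to $\CC_+$ by this map. We identify its elements with
their boundary values and write $f'$ for the complex derivative. Let
$\HH^q_-:=\{f^*:f\in\HH^q\}$. The following properties are standard:
\begin{itemize}
\item $\HH^2\cdot\HH^2\subset\HH^1$, $\HH^2\cap L^\infty=\HH^\infty$, and
$\HH^1\cap\HH^1_-$ consists of the constants;
\item for $f\in\HH^1$ one has $f(\cdot+iy)=P_y*f$, where
$P_y(x)=\frac{y}{\pi(x^2+y^2)}$, and in particular $f(i)=\int f\,d\nu$;
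\item the orthogonal projection $\Pi:L^2\to\HH^2$ is bounded on $L^q$ for $1<q<\infty$,
and it maps $f\in\HH^2_-$ to the constant $\int f\,d\nu$.
\end{itemize}
Moreover, for $f\in L^2$, $g\in\HH^2$ and $z\in\CC_+$,
\begin{equation}\label{cauchy}
(\Pi f)'(z)=\frac1{2\pi i}\int_\RR\frac{f(x)}{(x-z)^2}\,dx,\qquad
|g(z)|\le C\frac{|z+i|}{\sqrt{\im z}}\,\|g\|_2 .
\end{equation}

\noindent For the rest of this section, $U$ is a measurable Hermitian matrix function
with $|U|\le1$. We set
\[
U_+:=\Pi U-\frac12\int U\,d\nu,\qquad A:=U_+',\qquad U^y:=P_y*U,
\]
and $U_+^y:=U_+(\cdot+iy)$, $A^y:=A(\cdot+iy)$. Then $U=U_++U_+^*$, and \eqref{cauchy}
gives
\begin{equation}\label{Abound}
|A(z)|\le\frac1{2\im z}.
\end{equation}
Furthermore $U^y=U_+^y+(U_+^y)^*$, so that $\partial_xU^y=A^y+(A^y)^*$ and
$|D|U^y=-\partial_yU^y=-i(A^y-(A^y)^*)$. Expanding both sides, we find
\begin{equation}\label{alg}
-\frac i2\big[U^y,|D|U^y\big]=\frac12\partial_x(U^y)^2-U^yA^y-(A^y)^*U^y .
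\end{equation}
If $U=M\cdot\sigma$, the left-hand side equals $(M^y\wedge|D|M^y)\cdot\sigma$, where
$M^y=P_y*M$.

\noindent The operator $T_Uf:=\Pi(Uf)$ is self-adjoint on $\HH^2$, with norm at most
one. For $\mu\in\CC\setminus[-1,1]$ we define
\begin{equation}\label{defPhi}
a:=\Id-\frac U\mu,\qquad
\Phi=\Phi[U]:=\Big(1-\frac{T_U}\mu\Big)^{-1}\Id\in\HH^2,\qquad
d(\mu):=\dist(\mu,[-1,1]).
\end{equation}
The function $\Phi$ is holomorphic in $\mu$, including at $\mu=\infty$. For two
symbols, the resolvent identity reads
\begin{equation}\label{resolvent}
\Phi[U_1]-\Phi[U_2]=(\mu-T_{U_1})^{-1}\,\Pi\big((U_1-U_2)\Phi[U_2]\big).
\end{equation}
The next lemma is the classical factorization of sectorial symbols (cf.\ \cite{CG}).
We include the proof, since we need uniform bounds.

\begin{lemma}\label{lem:fact}
We have $a\Phi\in\HH^2_-$. The matrix $\Phi(z)$ is invertible for all $z\in\CC_+$,
$\Phi^{-1}\in\HH^2$, and
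\begin{equation}\label{Phibound}
\|\Phi\|_2+\|\Phi^{-1}\|_2\le C\big(1+d(\mu)^{-2}\big).
\end{equation}
If $\mu\ge2$ is real, then $Q:=\Phi^*a\Phi$ is a constant matrix and
$|Q^{\pm1}|+\|\Phi^{\pm1}\|_\infty\le C$. All constants are absolute.
\end{lemma}

\begin{proof}
By definition $\Pi(a\Phi)=\Id$. Thus $a\Phi\in\HH^2_-$, with mean $\Id$. Also
$\|\Phi\|_2\le C|\mu|/d(\mu)$.

\noindent Choose $\theta$ such that $\re(e^{i\theta}(\mu-s))\ge d(\mu)$ for all
$s\in[-1,1]$. Then $\re(e^{-i\theta}(\mu-s)^{-1})\ge d(\mu)(1+|\mu|)^{-2}$. By the
Lax--Milgram lemma, the operator $f\mapsto\Pi(fa^{-1})$ is invertible on $\HH^2$, and
its inverse has norm at most $(1+|\mu|)^2/(|\mu|d(\mu))$. Let $\Psi\in\HH^2$ be the
preimage of $\Id$, so that $\Psi a^{-1}\in\HH_-^2$ has mean $\Id$. The product
$\Psi\Phi=(\Psi a^{-1})(a\Phi)$ lies in $\HH^1\cap\HH^1_-$ and is therefore constant.
The mean is multiplicative on $\HH^2_-$, so this constant is $\Id$. Hence
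$\Psi=\Phi^{-1}$, and \eqref{Phibound} follows because $|\mu|\ge d(\mu)$.

\noindent Now let $\mu\ge2$, so that $\frac12\Id\le a\le\frac32\Id$. The function
$Q=\Phi^*(a\Phi)$ is Hermitian and lies in $\HH^1_-$. It is thus constant, and equal
to its mean $\Phi(i)^*$. By \eqref{Phibound}, $|Q^{\pm1}|\le C$. Finally
$\Phi^*\Phi\le2Q$ and $\Phi^{-1}=Q^{-1}\Phi^*a$ almost everywhere on $\RR$, which
gives the bounds in $L^\infty$.
\end{proof}

\begin{lemma}\label{lem:proj}
Let $\mu\ge2$ be real.
\begin{enumerate}[(i)]
\item If $Z\in\HH^2$ and $g\in L^2$ satisfy $aZ+g\in\HH^2_-$, then
$Q\Phi^{-1}Z+\Pi(\Phi^*g)$ is constant.
\item If $U$ is smooth with $\partial_xU\in L^\infty$, then $\Phi$ is locally
absolutely continuous on $\RR$, $\partial_x\Phi=\Phi'\in\HH^3$,
$\partial_x(a\Phi)\in\HH^2_-$, and
\begin{equation}\label{Phix}
\|\partial_x\Phi\|_3\le C\big(1+\|\partial_xU\|_3\big).
\end{equation}
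\end{enumerate}
\end{lemma}

\begin{proof}
For (i), multiply on the left by $\Phi^*\in\HH^\infty_-$, use $\Phi^*a=Q\Phi^{-1}$, and
apply $\Pi$.

\noindent For (ii), note that $\HH^\infty$ and $\HH^\infty_-$ are invariant under real
translations. We may therefore apply (i) with $Z=\Delta_h\Phi$ and
$g=(\Delta_ha)\Phi(\cdot+h)$, for which $aZ+g=\Delta_h(a\Phi)$. We evaluate the constant
at $z=i$ and use the boundedness of $\Pi$ on $L^3$. This gives
\[
\|\Delta_h\Phi\|_3\le C\big(\|\Delta_hU\|_3+|\Phi(i+h)-\Phi(i)|\big)
\le C\big(\|\Delta_hU\|_3+|h|\big),
\]
by Cauchy's estimate for $\Phi\in\HH^\infty$. We divide by $|h|$ and pass to the weak
limit in $L^3$.
\end{proof}

\section{Uniqueness of weak solutions}\label{sec:uniq}

\noindent We now turn to Theorem~\ref{thm:uniq}. For two solutions we write
$\delta M=M_1-M_2$, and likewise for the other quantities. The main step is the
following estimate for the harmonic extension of the difference. Its constants do not
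depend on the solutions, nor on the rate of convergence in \eqref{O}.

\begin{prop}\label{prop:diff}
Let $T,R>0$. There exist $C,c>0$, depending only on $T$ and $R$, with the following
property. If $M_1,M_2$ are Onsager solutions on $I$, with $0\in I\subset[-T,T]$, and
$\ee:=\|\delta M(0)\|_2$, then
\begin{equation}\label{diff}
\big|\partial_x(P_y*\delta M)(t,x)\big|\le Ce^{C/y}\ee^{cy}
\qquad\text{for }t\in I,\ |x|\le R,\ 0<y\le1.
\end{equation}
\end{prop}

\noindent We first draw the consequences.

\begin{proof}[Proof of Theorem~\ref{thm:uniq}]
After a translation in time, $\delta M(0)=0$. By \eqref{diff}, $P_y*\delta M(t)$ is
independent of $x$ for all $y\in(0,1]$, hence so is $\delta M(t)$. Applying
\eqref{mean} to both solutions and letting $R\to\infty$, we see that this constant
is zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:energy}]
Choose a time $t_0$ with $M(t_0)\in\WW^2(X)$. Theorem~\ref{thm:gwp} with initial time
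$t_0$, together with the density of rational maps, gives the first assertion.

\noindent For \eqref{logstab} we separate low and high frequencies. Parseval's
identity gives $\|M_j-P_y*M_j\|_{L^2(\TT)}^2\le2yE_0$. The mean of $\delta M$ is
conserved, so \eqref{diff} and Poincar\'e's inequality yield
\[
\|\delta M(t)\|_{L^2(\TT)}\le C\big(\ee+e^{C/y}\ee^{cy}+\sqrt{yE_0}\big),
\qquad0<y\le1.
\]
Let $L=\ln(1/\ee)$ and $y=KL^{-1/2}$, where $K=K(T)$ satisfies $cK-C/K\ge1$. If
$y\le1$, then $e^{C/y}\ee^{cy}\le e^{-\sqrt L}$ and \eqref{logstab} follows. If $y>1$,
it follows from $|\delta M|\le2$.
\end{proof}

\noindent To prove Proposition~\ref{prop:diff}, we first study a single Onsager
solution. Let $U(t)=M(t)\cdot\sigma$, and let $U_+$, $A$ and $\Phi$ be the associated
functions of Section~\ref{sec:tool}. We normalize the factor at the point $i$ by
setting
\begin{equation}\label{defGamma}
\Gamma(t,z):=\Phi(t,z)\Phi(t,i)^{-1},\qquad B(t):=\mu\,\Gamma'(t,i)-A(t,i).
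\end{equation}
By Lemma~\ref{lem:fact} and \eqref{cauchy}, $\Gamma^{\pm1}$ and $B$ are holomorphic in
$\mu\in\CC\setminus[-1,1]$. They are bounded uniformly in $t$, locally in $(\mu,z)$. They
are measurable in $t$, because $\Phi[U]$ depends continuously on $U\in L^2$ by
\eqref{resolvent}. The Neumann series $\Phi=\Id+\mu^{-1}\Pi U+O(\mu^{-2})$ gives,
uniformly in $t$,
\begin{equation}\label{expansion}
\Gamma=\Id+\frac{U_+(t,z)-U_+(t,i)}\mu+O(\mu^{-2}),\qquad B=O(\mu^{-1})
\qquad\text{as }\mu\to\infty.
\end{equation}

\begin{prop}\label{prop:transport}
Let $M$ be an Onsager solution on $I$ and let $\mu\in\CC\setminus[-1,1]$. Then
$\Gamma\in C^1(I\times\CC_+)$ and
\begin{equation}\label{transport}
\partial_t\Gamma+\mu\Gamma'=A\Gamma+\Gamma B\qquad\text{in }I\times\CC_+.
\end{equation}
\end{prop}

\noindent Condition \eqref{O} enters only through the next lemma, which is proved in
Section~\ref{sec:tech}.

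\begin{lemma}\label{lem:comm}
Let $M$ be a weak solution, $y>0$ and $S^y:=P_y*(U_+^*U_+)-(U_+^y)^*U_+^y$. Then
$t\mapsto U^y(t)$ is Lipschitz with values in $L^\infty$, and for almost every $t$
\begin{equation}\label{molleq}
\partial_tU^y=-U^yA^y-(A^y)^*U^y-\partial_xS^y,\qquad\partial_xS^y\in L^\infty(\RR).
\end{equation}
If $M$ is an Onsager solution, then
$\mathcal F_y(t):=\|S^y(t)\|_{3/2}\big(1+\|\partial_xU^y(t)\|_3\big)$ tends to zero in
$L^1(I)$ as $y\to0$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:transport}]
We first fix a real $\mu\ge2$ and $y>0$. Let $a_y$, $\Phi_y$ and $Q_y$ be the objects of
Section~\ref{sec:tool} for the symbol $U^y(t)$. By \eqref{resolvent} and
Lemma~\ref{lem:comm}, $\Phi_y$ is Lipschitz in time with values in $\HH^2$, hence
differentiable at almost every $t$. Since $\Phi_y$ is bounded, the product rule applies
to $a_y\Phi_y$ in $L^2$, and $\partial_t(a_y\Phi_y)\in\HH^2_-$.

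\noindent Set $\mathcal L:=\partial_t+\mu\partial_x$. From \eqref{molleq} and
$\partial_xU^y=A^y+(A^y)^*$ we get
\[
\mathcal La_y=-a_yA^y-(A^y)^*a_y+\mu^{-1}\partial_xS^y .
\]
The function $Z:=\mathcal L\Phi_y-A^y\Phi_y$ belongs to $\HH^2$, by
Lemma~\ref{lem:proj}(ii) and \eqref{Abound}. It satisfies
\[
a_yZ+\mu^{-1}(\partial_xS^y)\Phi_y
=\mathcal L(a_y\Phi_y)+(A^y)^*a_y\Phi_y\in\HH^2_- .
\]
Lemma~\ref{lem:proj}(i) and \eqref{cauchy} therefore yield
\[
Q_y\big(\Phi_y^{-1}Z\big)'(z)
=-\frac1{2\pi i\mu}\int_\RR\frac{\Phi_y^*(\partial_xS^y)\Phi_y}{(x-z)^2}\,dx .
\]
We integrate by parts. There are no boundary terms, since $\Phi_y$ is bounded and $S^y$
grows at most linearly. By Lemma~\ref{lem:fact}, H\"older's inequality and \eqref{Phix},
\begin{equation}\label{flux}
\big|\big(\Phi_y^{-1}Z\big)'(z)\big|
\le C_z\int_\RR|S^y|\big(1+|\partial_x\Phi_y|\big)\,d\nu\le C_z\mathcal F_y(t),
\end{equation}
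where $C_z$ is locally bounded in $\CC_+$ and independent of $t$ and $y$.

\noindent Let $\Gamma_y(z):=\Phi_y(z)\Phi_y(i)^{-1}$. In $\CC_+$ we compute
\[
Y:=\Gamma_y^{-1}\big(\partial_t\Gamma_y+\mu\Gamma_y'-A^y\Gamma_y\big)
=\Phi_y(i)\big(\Phi_y^{-1}Z\big)\Phi_y(i)^{-1}-\partial_t\Phi_y(i)\,\Phi_y(i)^{-1},
\]
where $A^y(z)=A(z+iy)$. The last term does not depend on $z$, so
$|Y'(z)|\le C_z\mathcal F_y$ by \eqref{flux}. Since $\Gamma_y(t,i)=\Id$ for all $t$, we
have $Y(i)=\mu\Gamma_y'(i)-A^y(i)=:B_y$. Integrating $Y'$ from $i$ to $z$, we obtain
\begin{equation}\label{approx}
\big|\partial_t\Gamma_y+\mu\Gamma_y'-A^y\Gamma_y-\Gamma_yB_y\big|(t,z)
\le C_z\mathcal F_y(t).
\end{equation}

\noindent Now let $y\to0$. For every $t$, $U^y(t)\to U(t)$ boundedly and almost
everywhere, so $\Phi_y(t)\to\Phi(t)$ in $\HH^2$ by \eqref{resolvent}. Thus $\Gamma_y$,
$\Gamma_y'$, $A^y$ and $B_y$ converge boundedly to $\Gamma$, $\Gamma'$, $A$ and $B$ at each
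point. We integrate \eqref{approx} in time and use Lemma~\ref{lem:comm} to find
\begin{equation}\label{integrated}
\Gamma(t,z)-\Gamma(s,z)=\int_s^t\big(-\mu\Gamma'+A\Gamma+\Gamma B\big)(\tau,z)\,d\tau
\qquad\text{for all }s,t\in I,\ z\in\CC_+ .
\end{equation}
So far $\mu\in[2,\infty)$. Both sides are holomorphic in the connected set
$\CC\setminus[-1,1]$, hence \eqref{integrated} holds throughout this set.

\noindent By \eqref{integrated}, $\Gamma$ is Lipschitz in time, locally uniformly in $z$.
By Cauchy's formula the same is true of $\Gamma'$. The function $A$ is continuous in
$(t,z)$, by \eqref{cauchy} and the weak continuity of $M$. The integrand in
\eqref{integrated} is therefore continuous, and the proposition follows.
\end{proof}

\noindent For $\eta>0$, let $\gamma_\eta$ be the positively oriented ellipse
$\{\cosh(\eta+i\theta):0\le\theta\le2\pi\}$, which encloses $[-1,1]$. Its foci are
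$\pm1$, so the triangle inequality gives
\begin{equation}\label{ellipse}
d(\mu)\ge\cosh\eta-1\ge\eta^2/2\qquad\text{for }\mu\in\gamma_\eta .
\end{equation}
The following lemma, also proved in Section~\ref{sec:tech}, is needed only for $\ee>0$.

\begin{lemma}\label{lem:three}
There are absolute constants $C,c>0$ such that, for Hermitian $U_1,U_2$ with
$|U_j|\le1$, for $0<\eta\le1$ and for $\mu\in\gamma_\eta$,
\[
\|\Phi[U_1]-\Phi[U_2]\|_2\le C\eta^{-4}\|U_1-U_2\|_2^{c\eta}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:diff}]
We first remove the term $\Gamma B$ from \eqref{transport}. For $j=1,2$, let $K_j(t)$
solve $\partial_tK_j=-B_jK_j$ with $K_j(0)=\Id$, and set $G_j:=\Gamma_jK_j$. Then
\begin{equation}\label{Geq}
\partial_tG_j+\mu G_j'=A_jG_j,\qquad G_j(0,z)=\Gamma_j(0,z).
\end{equation}
The matrix $K_j$ is invertible, independent of $z$ and holomorphic in
$\mu\in\CC\setminus[-1,1]$. By \eqref{expansion} it equals $\Id+O(\mu^{-1})$ at infinity.
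Hence $G_1G_2^{-1}$ is holomorphic in $\CC\setminus[-1,1]$, and
\begin{equation}\label{Pexp}
G_1G_2^{-1}(t,z)=\Id+\frac{\delta U_+(t,z)+\beta(t)}\mu+O(\mu^{-2})
\qquad\text{as }\mu\to\infty,
\end{equation}
for a matrix $\beta(t)$ which does not depend on $z$.

\noindent Fix $t\in I$ and $z_0=x+iy$, with $|x|\le R$ and $0<y\le1$. Let
$|z-z_0|\le y/2$ and $\eta:=y/(8(1+T))$. For $\mu$ on or inside $\gamma_\eta$ we have
$|\im\mu|\le2\eta$. The characteristic
\[
\zeta(s):=z-\mu(t-s),\qquad s\text{ between }0\text{ and }t,
\]
thus satisfies $\im\zeta(s)\ge y/4$ and $|\zeta(s)|\le C$. Let $\Theta_j(\mu)$ be the
value at $s=t$ of the solution of
\[
\frac{d\Theta}{ds}=A_j(s,\zeta(s))\,\Theta,\qquad\Theta|_{s=0}=\Id .
\]
This equation does not involve the factorization. Consequently $\Theta_j^{\pm1}$ is
holomorphic in a neighbourhood of the \emph{filled} ellipse, including the segment
$[-1,1]$. By \eqref{Abound} and Gronwall's lemma, $|\Theta_j^{\pm1}|\le e^{2T/y}$ on the
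filled ellipse.

\noindent For $\mu\in\gamma_\eta$, equation \eqref{Geq} gives
$G_j(t,z)=\Theta_j\,\Gamma_j(0,z-\mu t)$. We integrate $G_1G_2^{-1}$ over $\gamma_\eta$,
use \eqref{Pexp}, and subtract $\oint_{\gamma_\eta}\Theta_1\Theta_2^{-1}d\mu=0$. The
result is an exact formula for the difference:
\begin{equation}\label{formula}
\delta U_+(t,z)+\beta(t)=\frac1{2\pi i}\oint_{\gamma_\eta}
\Theta_1\Big(\Gamma_1\Gamma_2^{-1}(0,z-\mu t)-\Id\Big)\Theta_2^{-1}\,d\mu .
\end{equation}
The middle factor depends only on the initial data. At time zero, \eqref{defGamma}
gives
\[
\Gamma_1\Gamma_2^{-1}(\zeta)-\Id
=\Big(\delta\Phi(\zeta)-\Phi_1(\zeta)\Phi_1(i)^{-1}\delta\Phi(i)\Big)\Phi_2(\zeta)^{-1}.
\]
We estimate each factor at $\zeta=z-\mu t$ by \eqref{cauchy}, \eqref{Phibound},
\eqref{ellipse} and Lemma~\ref{lem:three}. Since $\|\delta U(0)\|_2=\ee$, the product is
at most $Cy^{-m}\ee^{cy}$ for some absolute exponent $m$. The right-hand side of
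\eqref{formula} is thus at most $Ce^{C/y}\ee^{cy}$ on the disc $|z-z_0|\le y/2$.

\noindent Cauchy's estimate on this disc eliminates $\beta(t)$ and gives
$|\delta A(t,z_0)|\le Ce^{C/y}\ee^{cy}$. As
$\partial_x(P_y*\delta U)(t,x)=\delta A(t,z_0)+\delta A(t,z_0)^*$, this is \eqref{diff}.
\end{proof}

\section{Technical estimates}\label{sec:tech}

\noindent Two lemmas of Section~\ref{sec:uniq} remain to be proved. We start with the
commutator estimate.

\begin{proof}[Proof of Lemma~\ref{lem:comm}]
\emph{The equation.} Testing \eqref{weak} with $P_y(x-\cdot)$, we obtain
\[
U^y(t,x)-U^y(s,x)=\int_s^t\NN\big(M(\tau),P_y(x-\cdot)\big)\cdot\sigma\,d\tau .
\]
By Lemma~\ref{lem:N} the integrand is bounded by a constant depending only on $y$. This
proves the Lipschitz continuity.

\noindent We compute the integrand at a time when $U^2=\Id$. Let $F:=U_+A$, which is
holomorphic in $\CC_+$, and let $F^\epsilon:=F(\cdot+i\epsilon)$. Since
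$U^\epsilon=U^\epsilon_++(U_+^\epsilon)^*$ and $A^\epsilon=\partial_xU_+^\epsilon$,
\begin{equation}\label{split}
U^\epsilon A^\epsilon+(A^\epsilon)^*U^\epsilon
=F^\epsilon+(F^\epsilon)^*+\partial_x\big((U_+^\epsilon)^*U_+^\epsilon\big).
\end{equation}
By \eqref{cauchy}, $U_+^\epsilon$ and $\Pi U^\epsilon$ have the same complex derivative,
so they differ by a constant. Evaluating this constant at $i$, we see that
$U_+^\epsilon\in\HH^2$ and $U_+^\epsilon\to U_+$ in $L^2$ as $\epsilon\to0$. As
$A^\epsilon\in\HH^\infty$, we have $F^\epsilon\in\HH^2$, hence
$P_y*F^\epsilon=F^{y+\epsilon}$. Combining \eqref{alg} and \eqref{split}, we find
\[
\NN\big(M^\epsilon,P_y(x-\cdot)\big)\cdot\sigma
=\Big(\partial_xP_y*\Big(\tfrac12(U^\epsilon)^2-(U_+^\epsilon)^*U_+^\epsilon\Big)
-F^{y+\epsilon}-(F^{y+\epsilon})^*\Big)(x).
\]
Let $\epsilon\to0$. The left-hand side converges by Lemma~\ref{lem:N}. On the right,
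$(U^\epsilon)^2\to\Id$ and $(U_+^\epsilon)^*U_+^\epsilon\to U_+^*U_+$ in $L^1$.
Therefore
\[
\partial_tU^y=-\partial_xP_y*(U_+^*U_+)-F^y-(F^y)^* .
\]
Using \eqref{split} with $\epsilon=y$, we arrive at the equation in \eqref{molleq}. All
its other terms are bounded, hence so is $\partial_xS^y$.

\smallskip\noindent\emph{The error.} Since $U_+^y=P_y*U_+$ and $P_y$ is an even
probability density, $S^y$ is a variance:
\[
S^y=\int_\RR P_y(h)\,(\Delta_hU_+)^*\Delta_hU_+\,dh-(U_+^y-U_+)^*(U_+^y-U_+)\ \ge0 .
\]
In particular
\begin{equation}\label{variance}
|S^y|\le\int_\RR P_y(h)\,|\Delta_hU_+|^2\,dh .
\end{equation}
By \eqref{cauchy}, $\Delta_hU_+-\Pi\Delta_hU$ is a constant, namely
$U_+(i+h)-U_+(i)-\int\Delta_hU\,d\nu$. We integrate \eqref{Abound} along the polygonal
path through $i$, $i(1+|h|)$, $h+i(1+|h|)$ and $h+i$, and get
$|U_+(i+h)-U_+(i)|\le C\ln(1+|h|)$. The boundedness of $\Pi$ on $L^3$ then yields
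\[
\|\Delta_hU_+\|_{L^3(I;L^3)}\le C\omega(h),\qquad
\omega(h):=\|\Delta_hU\|_{L^3(I;L^3)}+\ln(1+|h|),
\]
where $C$ may depend on $I$. By \eqref{O} and $|U|\le1$, the quotient
$\omega(h)/|h|^{1/3}$ is bounded on $\RR$ and tends to zero as $h\to0$. Since
$|h|^{2/3}P_1(h)$ is integrable, dominated convergence gives
\[
\int_\RR P_y(h)\,\omega(h)^k\,dh=\int_\RR P_1(h)\,\omega(yh)^k\,dh=o(y^{k/3}),
\qquad k=1,2 .
\]
By \eqref{variance} and Minkowski's inequality,
$\|S^y\|_{L^{3/2}(I;L^{3/2})}=o(y^{2/3})$. Moreover $\partial_xP_y$ has integral zero and
$|\partial_xP_y|\le P_y/y$, so that
\[
\|\partial_xU^y\|_{L^3(I;L^3)}\le\frac1y\int_\RR P_y(h)\,\omega(h)\,dh=o(y^{-2/3}).
\]
H\"older's inequality in time now shows that $\int_I\mathcal F_y\,dt\to0$.
\end{proof}

\noindent We finish with the dependence of the factor on its symbol.

\begin{proof}[Proof of Lemma~\ref{lem:three}]
Let $\ee=\|U_1-U_2\|_2\le2$. The function $f(w):=\Phi[U_1]-\Phi[U_2]$, evaluated at
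$\mu=\frac12(w+w^{-1})$, is holomorphic in $|w|>1$ with values in $\HH^2$. The circle
$|w|=e^\eta$ corresponds to $\gamma_\eta$. By \eqref{Phibound} and \eqref{ellipse},
\[
\|f(w)\|_2\le C\eta^{-4}\qquad\text{for }|w|=e^{\eta/2}.
\]
Fix an absolute constant $\eta_0\ge2$ such that $|\mu|\ge2\|\Pi\|_{L^4\to L^4}$ on
$\gamma_{\eta_0}$. On this curve the Neumann series for $\Phi[U_2]$ converges in $L^4$,
and \eqref{resolvent} gives
\[
\|f(w)\|_2\le C\|U_1-U_2\|_4\,\|\Phi[U_2]\|_4\le C\ee^{1/2}
\qquad\text{for }|w|=e^{\eta_0}.
\]
By Hadamard's three circles theorem, for $|w|=e^\eta$,
\[
\|f(w)\|_2\le(C\eta^{-4})^{1-\vartheta}(C\ee^{1/2})^{\vartheta},\qquad
\vartheta=\frac{\eta/2}{\eta_0-\eta/2}\ge\frac\eta{2\eta_0}.
\]
Since $\ee\le2$, the lemma follows with $c=1/(4\eta_0)$.
\end{proof}

\end{document}
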